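\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[BiLipschitz homogeneous geodesic planes]{Non-Euclidean biLipschitz homogeneous geodesic planes of every Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every real $Q\ge2$ we construct an Ahlfors $Q$-regular geodesic metric on the plane that is uniformly biLipschitz homogeneous and nowhere locally biLipschitz equivalent to the Euclidean plane. This answers questions of Le Donne and of Freeman, and determines the possible Hausdorff dimensions of biLipschitz homogeneous geodesic surfaces.
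\end{abstract}

\maketitle

\section{Introduction}

A geodesic surface with a transitive group of isometries is a Finsler surface, by a theorem of Berestovski\u\i\ \cite{Ber}. Le Donne \cite{LD} studied what remains true when isometries are replaced by biLipschitz maps. He proved that a locally biLipschitz homogeneous geodesic surface is locally doubling and locally linearly contractible, and that its Hausdorff dimension lies in $[2,\infty)$. He asked whether such a surface must be locally biLipschitz equivalent to the Euclidean plane, and whether it must satisfy a Poincar\'e inequality.

Rigidity is known when the maps form a suitable group. Transitive groups of smooth maps coming from a Lie group are treated in \cite{LD2}. Freeman \cite{Fr} showed that a proper, linearly locally connected, Ahlfors $2$-regular plane with a transitive \emph{group} of uniformly biLipschitz maps is biLipschitz equivalent to $\R^2$. He asked whether a transitive \emph{set} of such maps is enough \cite[Question 2.8]{Fr}.

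Without homogeneity there are many exotic examples. Laakso \cite{La} and Bishop \cite{Bi} constructed Ahlfors $2$-regular planes that have no biLipschitz parametrization. In topological dimension at least three, Eriksson-Bique and Le Donne \cite{EL} recently found Ahlfors regular geodesic manifolds of non-integer dimension with a Poincar\'e inequality.

We show that all three questions have negative answers, and that the bounds on the dimension in \cite{LD} cannot be improved.

\subsection{Definitions, results, and strategies}
A metric space is \emph{uniformly biLipschitz homogeneous} if, for some $L$, any point can be sent to any other by an $L$-biLipschitz homeomorphism of the whole space. This is stronger than the local homogeneity assumed in \cite{LD}. The space is \emph{Ahlfors $Q$-regular} if balls of radius $r$ have Hausdorff $Q$-measure comparable to $r^Q$, for all $r>0$. For quasisymmetric maps and Poincar\'e inequalities see \cite{He}.

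\begin{theorem}\label{main}
For every real $Q\ge2$ there is a proper geodesic metric $d$ on $\R^2$, quasisymmetric to the Euclidean metric, such that $X_Q=(\R^2,d)$ has the following properties.
\begin{enumerate}
\item It is uniformly biLipschitz homogeneous.
\item It is Ahlfors $Q$-regular.
\item No non-empty open subset of it has a biLipschitz embedding into the Euclidean plane.
\item With its Hausdorff $Q$-measure, it satisfies a weak $(1,1)$-Poincar\'e inequality if $Q=2$. If $Q>2$ it satisfies no weak $(1,p)$-Poincar\'e inequality, not even locally.
\end{enumerate}
\end{theorem}

Together with \cite[Theorem 1.1]{LD}, this gives the following.

\begin{corollary}
The set of Hausdorff dimensions of locally biLipschitz homogeneous geodesic surfaces is exactly $[2,\infty)$.
\end{corollary}

The space $X_2$ answers Freeman's question. Products with Euclidean spaces give uniformly biLipschitz homogeneous geodesic metrics on $\R^n$ of every real dimension $Q\ge n\ge2$. We do not decide whether every biLipschitz homogeneous geodesic surface is locally quasisymmetric to the plane.

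Here is the plan. Each metric comes from a doubling measure $\mu$, and the task is to find a transitive family of quasiconformal maps that preserve $\mu$ up to a bounded factor.

\begin{description}
\item[For $Q>2$] The measure is the square of Kahane's measure \cite{Ka}, which favours the ternary digit $1$. It behaves well under affine maps that shift the digits of each coordinate and possibly exchange the coordinates. We modify a given map so that it becomes such an affine map on a grid of thin strips, and we repeat the operation in the remaining cells. The main estimate, Proposition \ref{step}, says that this can be done without increasing the distortion of $\mu$ in the remaining cells. Applied to the inverse map, the operation does not decrease that distortion. Choosing between the two options keeps it bounded. The scheme is a form of convex integration, cf.~\cite{MS}.

\item[For $Q=2$] We list the maps first, and then build a weight that is almost invariant under them. To do so we discount words according to their length, a device used in one-dimensional dynamics in \cite{DKN}. The weight blows up slowly on carpets of the kind introduced by Bishop \cite{Bi}, and his argument rules out a biLipschitz parametrization.
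\end{description}

\section{Preliminaries}

Discs $B(z,r)$ and $\dist$ are Euclidean, and $\approx$ denotes equality up to a bounded factor. We use two standard facts. A $K$-quasiconformal homeomorphism of $\R^2$ is quasisymmetric, quantitatively. A homeomorphism that is a locally uniform limit of $K$-quasiconformal maps is $K$-quasiconformal.

\subsection{From measures to metrics}
Let $\mu$ be a doubling measure on $\R^2$ and put
\[d_\mu(z,z')=\mu(B(z,|z-z'|))^{1/Q}.\]
A homeomorphism $F$ of $\R^2$ is \emph{$K$-good} if it is $K$-quasiconformal and $K^{-1}\mu(E)\le\mu(F(E))\le K\mu(E)$ for all Borel sets $E$.

\begin{lemma}\label{metric}
Suppose there are length metrics $d_n$ on $\R^2$ and numbers $\varrho_n\to0$ such that $d_n(z,z')\approx d_\mu(z,z')$ for $|z-z'|\ge\varrho_n$, uniformly in $n$. Then there is a proper geodesic metric $d\approx d_\mu$. It is Ahlfors $Q$-regular and quasisymmetric to the Euclidean metric. For each $K$, the $K$-good maps are uniformly biLipschitz for $d$.
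\end{lemma}

\begin{proof}
For $r\le R$, doubling bounds $\mu(B(z,r))/\mu(B(z,R))$ above and below by constant multiples of positive powers of $r/R$. If $r\ge\varrho_n$ and $|z-z'|\le r$, the triangle inequality through a point at distance $2r$ from $z$ gives $d_n(z,z')\le C\mu(B(z,r))^{1/Q}$. So a subsequence of $d_n$ converges locally uniformly to a metric $d\approx d_\mu$.

The power bounds show that $d$ is proper and quasisymmetric to the Euclidean metric, and that $d$-balls of radius $r$ have $\mu$-measure $\approx r^Q$. Hence $\mu$ is comparable to the Hausdorff $Q$-measure. Approximate midpoints for $d_n$ subconverge to midpoints for $d$, so $d$ is geodesic. If $F$ is good, quasisymmetry and doubling give
\[d_\mu(Fz,Fz')^Q\approx\mu\bigl(F(B(z,|z-z'|))\bigr)\approx d_\mu(z,z')^Q.\qedhere\]
\end{proof}

\subsection{Counting digits}
A number \emph{has level $n$} if it lies in $3^{-n}\Z$, and is \emph{triadic} if it has some level. Triadic intervals and squares of level $n\in\Z$ have side $3^{-n}$. The $i$-th digit of $x\in\R$ is $\lfloor3^ix\rfloor\bmod3$. Let $N(x;a,b)$ be the number of $i$ with $a<i\le b$ for which this digit is $1$. Put $N(x,b)=N(x;-\infty,b)$, which is finite. For $z=(x,y)$ put $N(z;a,b)=N(x;a,b)+N(y;a,b)$, and similarly for $N(z,b)$.

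\begin{lemma}\label{digits}
\begin{enumerate}
\item If $t$ has level $a$, then $N(3^jx+t;a,b)=N(x;a+j,b+j)$.
\item $|N(x;a,b)-N(x';a,b)|\le1+3^b|x-x'|$.
\item Replacing $x$ by $-x$ or by $x\pm3^{-i}$ changes $N(x;a,b)$ by at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim is clear. Adding $1$ to an integer turns its final digits $2$ into $0$ and changes at most one other digit. The map $n\mapsto-n-1$ exchanges the digits $0$ and $2$. These two remarks give the other claims.
\end{proof}

\subsection{Existence of the metric for $Q>2$}
Choose $\alpha_0<\alpha_1<1$ with
\[\alpha_0(2\alpha_0+\alpha_1)=1,\qquad 2\alpha_0^Q+\alpha_1^Q=1.\]
This is possible for every $Q>2$. Indeed, as $\alpha_0$ decreases from $1/\sqrt3$ to $1/2$, the number $\alpha_1$ given by the first equation increases from $1/\sqrt3$ to $1$. The exponent given by the second equation then moves continuously from $2$ to $\infty$.

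For a triadic interval $I$ of level $n$ with interior point $x$, put $\ell(I)=\alpha_0^n(\alpha_1/\alpha_0)^{N(x,n)}$. There is a non-atomic measure $\nu$ on $\R$ with $\nu(I)=\ell(I)^Q$, and it is doubling by Lemma \ref{digits}. Until the end of Section 4, let $\mu=\nu\times\nu$. Put
\[\omega=(\alpha_1/\alpha_0)^Q,\qquad \theta=\frac{2\log(1/\alpha_0)}{\log(\alpha_1/\alpha_0)},\qquad M(z,n)=N(z,n)-\theta n.\]
A triadic square of level $n$ with interior point $z$ has measure $\omega^{M(z,n)}$, and $\mu(3E)=\omega^\theta\mu(E)$. The number $M(z,n)$ changes by $O(1)$ if $n$ changes by $O(1)$ and $z$ by $O(3^{-n})$. Since $\alpha_1<1$, we have
\[\theta>2.\]

\begin{lemma}
The measure $\mu$ satisfies the hypothesis of Lemma \ref{metric}.
\end{lemma}

Similar weighted metrics on the Sierpi\'nski carpet are studied in \cite{GQR}.

\begin{proof}
Let $d_n$ be the length metric with density $3^n\ell(I)\ell(J)$ on each square $I\times J$ of level $n$, taking the least adjacent value on edges. Let $S$ be a square of level $m\le n$. Since $\alpha_0(2\alpha_0+\alpha_1)=1$, each side of $S$ has length at most $\mu(S)^{1/Q}$. Passing from a square to a child multiplies $\mu^{1/Q}$ by at most $\alpha_1^2<1$. Moving along sides of descendants of $S$, we see that $S$ has diameter at most $C\mu(S)^{1/Q}$.

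Conversely, a path from $S$ that leaves the $3\times3$ block of squares around $S$ crosses a column or a row of the block, say the column over $I$. With $J$ ranging over the three rows and $I'$ over the intervals of level $n$, its length is at least
\[\sum_{I'\subset I}\ell(I')\,\alpha_0^{n-m}\min_J\ell(J)=\ell(I)\min_J\ell(J)\approx\mu(S)^{1/Q}.\qedhere\]
\end{proof}

This defines $X_Q$ for $Q>2$ and proves part (2) of Theorem \ref{main}. Part (3) follows, because open sets have dimension $Q$.

Call $g(x,y)=(\pm3^ix+t_1,\pm3^{i'}y+t_2)$ \emph{admissible} if $i,i'\in\Z$ and $t_1,t_2$ are triadic.

\begin{lemma}\label{adm}
Let $l\ge1$. Suppose that $|i|,|i'|\le l$ and that $t_1,t_2$ have level $m+l$. Put $e(z)=M(gz,m)-M(z,m)$. Then
\[M(gz,n)-M(z,n)=e(z)+O(l)\qquad\text{for all }n\ge m.\]
On a square of level $m+2l$ containing $z$, the map $g$ multiplies $\mu$ by a constant of the form $\omega^{e(z)+O(l)}$.
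\end{lemma}

\begin{proof}
Each coordinate of $g$ maps triadic intervals of level $m+2l$ onto triadic intervals, and preserves the subsequent digits up to exchanging $0$ and $2$. Now apply Lemma \ref{digits}.
\end{proof}

\section{The defect function}

Let $k$ be a large integer, depending only on $Q$, and put
\[\eps=3^{-k},\qquad\eta=\eps^2,\qquad\Lambda=3^{50},\qquad\kappa=1-\eta/\Lambda.\]
In this section the constants $c$, $C$ and those in $O(\cdot)$ depend only on $Q$. \emph{They do not depend on $k$.} Constants that may depend on $k$ are written $C_k$.

Let $\mathcal C(A,H)$ be the set of matrices
\[\begin{pmatrix}a&-b\\ b'&a'\end{pmatrix},\qquad a,a'\in[1/A,A],\quad b,b'\in[\eps/H,H\eps].\]
It is a compact convex set of invertible matrices. A Lipschitz map $f$ of $\R^2$ whose derivative lies a.e.\ in such a set is a biLipschitz homeomorphism, since $f(s)-f(s')$ is the image of $s-s'$ under a matrix of the set.

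\begin{definition}
A \emph{cell of type $(A,H)$} is a triple $(\Omega,f,j)$, where $\Omega\subset\R^2$ is bounded and open, $f:\R^2\to\R^2$ is Lipschitz, $j\in\Z$, and $3^jR_1(Df)R_2\in\mathcal C(A,H)$ a.e.\ for some fixed signed permutation matrices $R_1,R_2$. Its \emph{defect} at $s\in\Omega$ is
\[\Delta(s)=M(f(s),n+j)-M(s,n),\qquad n=\lfloor-\log_3\dist(s,\partial\Omega)\rfloor.\]
\end{definition}

Thus $\omega^{\Delta(s)}$ is comparable to the factor by which $f$ changes the measure of the largest disc about $s$ in $\Omega$. All our cells have $A,H\le3^{20}$. Hence, if $s'$ is a point of $\partial\Omega$ nearest to $s$,
\begin{equation}\label{bdry}
\Delta(s)=M(f(s'),n+j)-M(s',n)+O(1).
\end{equation}

\begin{proposition}\label{step}
Let $A,H\in[3,3^{20}]$ be powers of $3$, and let $(\Omega,f,j)$ be a cell of type $(A,H)$ with $\Delta^-\le\Delta\le\Delta^+$. There are a homeomorphism $f^*$ of $\R^2$, equal to $f$ off $\Omega$, and disjoint open sets $\Omega_i\subset\Omega$ with the following properties, where $Z=\Omega\setminus\bigcup_i\Omega_i$.
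\begin{enumerate}
\item The map $3^jf^*$ is $C_k$-biLipschitz. On $\overline{\Omega_i}$, the map $f^*$ agrees with the map of a cell $(\Omega_i,f_i,j+k)$ of type $(3^5H,3)$. The diameters of $\Omega_i$ and $f^*(\Omega_i)$ are at most half those of $\Omega$ and $f(\Omega)$.
\item For $s\in\Omega$ and $r=\dist(s,\partial\Omega)$, the set $Z\cap B(s,r)$ contains a disc of radius $r/C_k$.
\item For Borel sets $E\subset Z$,
\[\omega^{\Delta^--C_k}\mu(E)\le\mu(f^*(E))\le\omega^{\Delta^++C_k}\mu(E).\]
\item The defect $\Delta_i$ of each new cell has oscillation at most $C_k$, and
\[\Delta^--C_k\le\Delta_i\le\Delta^+-(\theta-2)k+C.\]
\end{enumerate}
\end{proposition}

The proof occupies the rest of the section. Replacing $f$ by $3^jR_1\circ f\circ R_2$ adds $\theta j+O(1)$ to all defects and multiplies the measures of all images by $\omega^{\theta j}$. So we assume that $j=0$ and $Df\in\mathcal C(A,H)$.

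\subsection{A change of coordinates}
Write $s=(x,y)$ for points of the source and $w=(u,v)$ for points of the target. As in Minty's parametrization of monotone graphs \cite{Mi}, we use other linear coordinates $(p,t)$ on $\R^2\times\R^2$:
\begin{equation}\label{coord}
p=s-w/\Lambda,\quad t=w-\eta s;\qquad \kappa s=p+t/\Lambda,\quad\kappa w=t+\eta p.
\end{equation}
The map $s\mapsto s-f(s)/\Lambda$ is a $2$-biLipschitz homeomorphism. Let $(x^0,y^0)$ be its inverse and let $\Omega'$ be the image of $\Omega$. The graph of $f$ is a graph $t=T(p)$, and multiplying out gives
\[DT=(Df-\eta I)(I-Df/\Lambda)^{-1}\in\mathcal C(2A,2H).\]
By \eqref{coord}, $\partial_1x^0$ and $\partial_2y^0$ lie in $[1,2]$, while $\partial_2x^0$ and $\partial_1y^0$ are $O(\eps)$.

Put $\rho(p)=\dist(p,\partial\Omega')$, and let $\delta$ be a small absolute constant, fixed below. The \emph{Whitney squares} are the maximal closed triadic squares $W\subset\Omega'$ whose side satisfies $h_W\le\delta\eps\dist(W,\partial\Omega')$. For $p\in W$ we have $\delta\eps\rho(p)/4\le h_W\le\delta\eps\rho(p)$. Since sides are powers of $3$,
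\begin{equation}\label{whit}
h_W\le3h_{W'}\quad\text{whenever $W$ and $W'$ both meet }B(p,\rho(p)/10).
\end{equation}
Cut each Whitney square into nine equal squares, called \emph{tiles}. When we work at a point $p$ or on a tile, $h=3^{-m}$ denotes the side of a Whitney square containing it.

\subsection{Approximation by step functions}
We replace $T_1$ by a step function of $p_1$, and $T_2$ by a step function of $p_2$. Each of the two stages below is described for $T_1$. It is applied to $T_2$ with the coordinates exchanged and the signs of the slopes reversed.

\emph{First stage.} Let $W$ be a Whitney square with lower left corner $a=(a_1,a_2)$. Choose $x_W,y_W\in h_W\Z$ within $h_W$ of $x^0(a),y^0(a)$. Put
\begin{equation}\label{cone}
\Gamma_W(\sigma)=\min_{\beta\in\{\eps/(9H),\,9H\eps\}}\bigl(c_\beta-\beta y^0(a_1,\sigma)-\eta x_W\bigr),
\end{equation}
where $c_\beta\in h_W\Z$ is chosen so that each of the two functions is within $h_W$ of $T_1(a)$ at $\sigma=a_2$. Comparing their slopes with those of $T_1$, we get
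\begin{equation}\label{below}
\Gamma_W(p_2)-T_1(p)\le h_W-c(p_1-a_1)-c\eps|p_2-a_2|\qquad(p_1\ge a_1).
\end{equation}
Also $|\Gamma_W(p_2)-T_1(p)|\le Ch_W$ for $p\in W$.

The \emph{grid} of $W$ is $(h_W/9)\Z$. At each grid point, round $\Gamma_W$ to the nearest element of
\begin{equation}\label{values}
\frac{\eps h_W}{3^5H}\,\Z-\eta x_W,
\end{equation}
and interpolate linearly. The resulting function $\hat\Gamma_W$ is within $C\eps h_W$ of $\Gamma_W$, and its slopes lie in $[-27H\eps,-\eps/(27H)]$. For $p\in\Omega'$ put
\begin{equation}\label{sup}
\hat T_1(p)=\sup\{\hat\Gamma_W(p_2):a_1(W)\le p_1\}.
\end{equation}

This supremum is local. Indeed, $h_W\le\delta\eps(\rho(p)+|p-a|)$, so for small $\delta$ inequality \eqref{below} gives
\[\hat\Gamma_W(p_2)-T_1(p)\le8h-\tfrac c2(p_1-a_1)-\tfrac c2\eps|p_2-a_2|.\]
For a square containing $p$, the left side is at least $-Ch$. Hence $\hat T_1=T_1+O(h)$, and only the squares with
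\begin{equation}\label{rel}
0\le p_1-a_1\le Ch,\qquad|p_2-a_2|\le Ch/\eps
\end{equation}
matter. We call them \emph{relevant} at $p$. Here $C$ does not depend on $\delta$. So we can fix $\delta<1/100$ such that relevant squares meet $B(p,\rho(p)/20)$, and then \eqref{whit} applies to them.

\emph{Second stage.} Let $I$ be an interval between consecutive grid points of $W$. Let $t^I$ be the value of $\hat T_2$ at the midpoint of $\{a_1\}\times I$, or $0$ if that point is not in $\Omega'$. View the graph $t_1=\hat\Gamma_W(\sigma)$, $\sigma\in I$, in the coordinates
\begin{equation}\label{ref}
\tilde y=(\sigma+t^I/\Lambda)/\kappa,\qquad\tilde u=(t_1+\eta a_1)/\kappa.
\end{equation}
It is a segment, with unchanged slope.

Mark its points at relative distances $3^{-1},3^{-2},\dots$ from either end. Move a marked point at horizontal distance about $3^{-r}$ from the nearer end to a nearest point whose $\tilde y$ has level $r+C$ and whose $\tilde u$ has level $r+k+C$. If the integer $C$ is large, the slopes between consecutive points change by a factor less than $2$. Join consecutive points by two segments, of slopes $-\eps/(81H)$ and $-81H\eps$.

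This gives a function $\Gamma^*_W$ that has only these two slopes and equals $\hat\Gamma_W$ at the grid points. Moreover, at a point of its graph with $\dist(\sigma,\partial I)\approx3^{-r}$,
\begin{equation}\label{fine}
\tilde u+\beta\tilde y\ \text{ has level }r+k+O(1),\quad\text{for some power of three }\beta=3^{-k+O(1)}.
\end{equation}
Define $T^*_1$ by \eqref{sup} with $\Gamma_W^*$ in place of $\hat\Gamma_W$. Since $\Gamma^*_W=\Gamma_W+O(\eps h_W)$, the locality argument applies again, and
\begin{equation}\label{close}
T^*=T+O(h)\quad\text{on }\Omega'.
\end{equation}
Put $T^*=T$ off $\Omega'$. By \eqref{close}, $T^*$ is continuous at the points outside $\Omega'$. Hence on the whole plane $T_1^*$ is non-decreasing in $p_1$ and $C\eps$-Lipschitz in $p_2$.

By \eqref{whit}, relevant squares have $a_1\in(h/3)\Z$, and their grids contain $(h/3)\Z$. Therefore, on a tile minus its vertical sides, $\hat T_1$ and $T_1^*$ depend only on $p_2$. On each open horizontal side they equal the same constant, which belongs to \eqref{values} for a relevant $W$. The symmetric statements hold for $\hat T_2$ and $T_2^*$.

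\subsection{The new map}
Let $\G$ be the graph of $T^*$ with its jumps filled in. That is, $(p,t)\in\G$ if
\[T_1^*(p_1-,p_2)\le t_1\le T_1^*(p_1+,p_2),\qquad T_2^*(p_1,p_2-)\le t_2\le T_2^*(p_1,p_2+).\]
We claim that $\G$ is the graph $w=f^*(s)$ of a Lipschitz map of $\R^2$.

Any two points of $\G$ satisfy $\langle p-p',t-t'\rangle\ge-C\eps|p-p'|^2$. Hence
\[\kappa^2|s-s'|^2\ge\tfrac12|p-p'|^2+|t-t'|^2/\Lambda^2,\]
so $(p,t)$ is a Lipschitz function of $s$ on $\G$. To see that every $s$ occurs, consider the equation $\kappa s=p+t/\Lambda$. For given $p_2$, its first coordinate and the first condition defining $\G$ determine exactly one $p_1$, by monotonicity. This $p_1$ is a $C\eps$-Lipschitz function of $p_2$. The same holds with the coordinates exchanged, and the contraction principle gives a solution. This proves the claim. Clearly $f^*=f$ off $\Omega$.

The part of $\G$ over an open vertical side of a tile, an open horizontal side, or a vertex lies respectively in the graph of the admissible map
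\begin{equation}\label{frozen}
(\Lambda(x-p_1),\ \eta y+t_2),\qquad(\eta x+t_1,\ \Lambda(y-p_2)),\qquad\Lambda(s-p).
\end{equation}
The constants in these formulas have level $m+2k+O(1)$.

Let the $\Omega_i$ be the sets of points $s$ lying over the open tiles. On an open tile $T^*=(\tau_1(p_2),\tau_2(p_1))$. Extend $\tau_1$ and $\tau_2$ to $\R$ using the same slopes. By \eqref{coord} this defines a Lipschitz map $f_i$ of $\R^2$, with
\[Df_i=\frac1{1+\beta\gamma/\Lambda^2}\begin{pmatrix}\eta+\beta\gamma/\Lambda&-\kappa\beta\\ \kappa\gamma&\eta+\beta\gamma/\Lambda\end{pmatrix},\qquad\beta,\gamma\in\Bigl\{\frac{\eps}{81H},\,81H\eps\Bigr\}.\]
The diagonal entries lie in $[\eta/2,2\eta]$, because $\Lambda\ge(81H)^2$. Divide the matrix by $\eps$, exchange its rows, and change the sign of the second column. The result lies in $\mathcal C(3^5H,3)$.

Almost everywhere, then, $Df^*$ has diagonal entries in $[\eta/2,\Lambda]$, upper right entry in $[-1,0]$ and lower left entry in $[0,1]$. These conditions define a compact convex set of invertible matrices. So $f^*$ is a $C_k$-biLipschitz homeomorphism. The sets $\Omega_i$ and $f^*(\Omega_i)$ have diameter $O(h)=O(\eps\rho)$. This proves (1).

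For (2), let $p$ be the point under $s$, and follow the horizontal segment of length $h/\eps$ starting at $p$. By \eqref{close}, $T_1^*$ increases along it by at least $ch/\eps$. It does so in $O(1/\eps)$ jumps, so one jump is at least $ch$. Along the corresponding vertical side of a tile, the two ends of this jump move by only $O(\eps h)$, and $t_2$ is constant. By \eqref{coord}, the points $s$ over this side fill a set containing a square of side $ch$. This square lies in $Z\cap B(s,r)$, and $h\approx\eps r$.

Finally, let $(s,w)\in\G$ lie over a closed tile. Then $\dist(s,\partial\Omega)\approx3^{k-m}$, and $w=f(s)+O(h)$ by \eqref{close}. Thus
\begin{equation}\label{old}
M(w,m-k)-M(s,m-k)=\Delta(s)+O(1),
\end{equation}
and this quantity varies by $O(1)$ over the tile. Lemma \ref{adm}, applied to the maps \eqref{frozen}, now gives (3). Together with \eqref{bdry}, it also gives the oscillation bound and the lower bound in (4).

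\subsection{The upper bound for the defect}

\begin{lemma}\label{key}
Let $s\in\partial\Omega_i$ and $w=f^*(s)$. For all $n\ge m$,
\[N(w;m,n+k)\le N(s;m-k,n)+C.\]
\end{lemma}

\begin{proof}
By Lemma \ref{digits}(2) it suffices to treat a dense set of boundary points. By symmetry, we may assume that $p$ lies on an open vertical side of the tile and that $p_2$ is not triadic. Then $t_1=\Gamma^*_W(p_2)$ for a relevant $W$, and $p_2$ is interior to a grid interval $I$ of $W$. Also
\begin{equation}\label{t2}
t_2\in\frac{\eps h_{W'}}{3^5H}\,\Z-\eta y_{W'}
\end{equation}
for a square $W'$ relevant for $T_2^*$. From \eqref{rel}, \eqref{close} and the bounds on the derivatives of $x^0,y^0$, we get
\begin{equation}\label{near}
x=x_W+O(h),\qquad y=y_{W'}+O(h),\qquad y=y^0(a_1,p_2)+O(h).
\end{equation}

Write $\doteq$ for equality up to $O(1)$, and put $n'=\max(m,n-k)$. Using Lemma \ref{digits} throughout, we prove:
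\begin{align*}
\text{(a)}\quad&N(v;m,m+k)\doteq N(x;m-k,m),\\
\text{(b)}\quad&N(v;m+k,n+k)\doteq N(y;m,n'),\\
\text{(c)}\quad&N(u;m,n)\doteq N(x;m,n),\\
\text{(d)}\quad&N(u;n,n+k)\le N(y;m-k,m)+N(y;n',n)+O(1).
\end{align*}
The lemma is the sum of these four relations.

(a) We have $u=t_1+\eta x$. So \eqref{cone} and \eqref{near} give $u=c_\beta-\beta y+O(\eps h)$, where $c_\beta$ has level $m+1$ and $\beta=3^{-k+O(1)}$ is a power of three. Hence
\begin{equation}\label{cross}
N(u;m,m+k)\doteq N(y;m-k,m).
\end{equation}
This argument is valid over the whole closed tile, and its symmetric version is (a).

(b) We have $v=t_2+\eta y$. By \eqref{t2} and \eqref{near}, $v$ is within $O(\eta h)$ of a number of level $m+k+O(1)$. So $N(v;m+k,m+2k)=O(1)$. Since $t_2$ has level $m+2k+O(1)$, the digits of $v$ after position $m+2k+O(1)$ are those of $y$, shifted by $2k$.

(c) We have $u=\Lambda(x-p_1)$, and $p_1$ has level $m+1$.

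(d) Let $\sigma_0$ be the end of $I$ nearest to $p_2$, and let $|p_2-\sigma_0|\approx3^{-r}$ with $r\ge m$. We count separately the digits of $u$ up to position $r+k$ and those after it.

For the first group, put $u_0=(\Gamma_W^*(\sigma_0)+\eta p_1)/\kappa$, so that $u=u_0+O(3^{-r-k})$. We have
\[u_0=\kappa u_0+3^{-2k-50}u_0=\Gamma^*_W(\sigma_0)+\eta(p_1+u_0/\Lambda).\]
By \eqref{values}, $\kappa u_0$ has level $m+2k+O(1)$. So the first equality shows that the digits of $u_0$ are periodic after position $m+O(1)$, with period $2k+50$.

Since $p_1+u_0/\Lambda=x_W+O(h)$, the second equality and \eqref{values} show that $u_0$ is within $O(\eta h)$ of a number of level $m+k+O(1)$. Thus $N(u_0;m+k,m+2k)=O(1)$, and a whole period contains $N(u_0;m,m+k)+O(1)$ digits $1$. By \eqref{cross},
\[N(u;n,\min(n,r)+k)\le N(u_0;n,n+k)+O(1)\le N(y;m-k,m)+O(1).\]

For the second group we use \eqref{fine}. By \eqref{coord} and \eqref{ref},
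\[u-\tilde u=\eta(p_1-a_1)/\kappa,\qquad y-\tilde y=(t_2-t^I)/(\Lambda\kappa).\]
We claim that both differences are sums of $O(1)$ terms of the form $\pm3^{-i}/\kappa$. For the first, $p_1-a_1$ is $O(h)$ and has level $m+1$.

For the second, \eqref{whit} shows that nearby tiles have side at least $|I|$. So $\hat T_2(a_1,\cdot)$ is constant inside $I$, and
\[t_2-t^I=\hat T_2(p_1,p_2)-\hat T_2(a_1,p_2)=O(\eps h).\]
Moreover, $a_1$ belongs to the grids of all nearby squares. Hence $t^I$ also has the form \eqref{t2}, for a square $W''$ with $y_{W''}=y+O(h)$. Therefore $t_2-t^I$ is the sum of $\eta(y_{W''}-y_{W'})$, which is a bounded integer multiple of $3^{-m-2k-1}$, and of a number of size $O(\eps h)$ and level $m+k+O(1)$. This proves the claim.

Now $1/\kappa=\sum_{l\ge0}3^{-l(2k+50)}$. So adding $\pm3^{-i}/\kappa$ changes $N(\cdot\,;a,b)$ by $O(1)$ whenever $b-a\le k$. Indeed, the terms of level $a$ have no effect, at most one term falls in the range $(a,b]$, and the rest sum to $O(3^{-b})$. In such ranges we may therefore replace $(y,u)$ by $(\tilde y,\tilde u)$. Then \eqref{fine} gives
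\[N(u;\max(n,r+k),n+k)\doteq N(y;\max(n-k,r),n)\le N(y;n',n).\]
This proves (d).
\end{proof}

Trivially $N(w;m-k,m)\le2k$. So \eqref{old} and Lemma \ref{key} give, for $s\in\partial\Omega_i$ and $n\ge m$,
\begin{align*}
M(w,n+k)-M(s,n)&=\Delta(s)+N(w;m-k,n+k)-N(s;m-k,n)-\theta k+O(1)\\
&\le\Delta^++2k-\theta k+O(1).
\end{align*}
By \eqref{bdry} for the new cell, this is the upper bound in (4). Proposition \ref{step} is proved.

\section{Consequences of the defect estimate}

\subsection{Existence of good maps}
The \emph{inverse} of a cell $(\Omega,f,j)$ is $(f(\Omega),f^{-1},-j)$. Its defect at $f(s)$ is $-\Delta(s)+O(1)$. Call a cell \emph{standard} if both it and its inverse have type $(3^{14},3^{14})$. A matrix in $\mathcal C(3^6,3)$ has determinant in $[3^{-12},3^{13}]$, and inverting it shows that cells of type $(3^6,3)$ are standard.

A \emph{descending round} applies Proposition \ref{step} to a standard cell, and then again to every new cell. The types change as
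\[(3^{14},3^{14})\to(3^{19},3)\to(3^6,3),\]
so the resulting cells are standard. An \emph{ascending round} is a descending round applied to the inverse cell, followed by inversion.

We now fix $k$ so large that $(\theta-2)k$ absorbs the constant $C$ in Proposition \ref{step}(4) and the errors made in inverting. The new defects then have oscillation at most $C_k$. They lie in $[\inf\Delta-C_k,\sup\Delta]$ after a descending round, and in $[\inf\Delta,\sup\Delta+C_k]$ after an ascending round.

\begin{proposition}\label{fill}
Let $(\Omega,f,0)$ be a standard cell with bounded defect. There is a quasiconformal homeomorphism $F$ of $\R^2$, equal to $f$ off $\Omega$, with $\mu(F(E))\approx\mu(E)$ for Borel sets $E\subset\Omega$.
\end{proposition}

\begin{proof}
Enlarge $C_k$ so that $|\Delta|\le C_k/2$, and start with $F_0=f$. To pass from $F_n$ to $F_{n+1}$, perform one round in each current cell. Take it descending if $\sup\Delta\ge0$ on that cell, and ascending otherwise. In the first case $\inf\Delta\ge-C_k$ on the cell. By induction, all defects stay in $[-2C_k,2C_k]$.

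At each stage the modifications are uniformly biLipschitz and take place on disjoint open sets, with unchanged boundary values and images. So each $F_n$ is biLipschitz. By Proposition \ref{step}(1), its dilatation is bounded independently of $n$. The diameters of the cells and of their images decay geometrically. Hence $F_n$ and $F_n^{-1}$ converge uniformly, and $F=\lim F_n$ is quasiconformal.

Let $Y$ be the set of points that lie in a cell at every stage. By Proposition \ref{step}(3) and the bound on the defects, $\mu(F(E))\approx\mu(E)$ for $E\subset\Omega\setminus Y$.

It remains to show that $\mu(Y)=\mu(F(Y))=0$. Use Proposition \ref{step}(2), in the source or in the target according to the round, and the quasisymmetry of $F$. Each point of $Y$ is then the centre of arbitrarily small discs that contain a disc of comparable radius disjoint from $Y$. The same holds for $F(Y)$. So neither set has a density point for the doubling measure $\mu$, and both are null.
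\end{proof}

\begin{lemma}\label{moves}
There is $R>2$ with the following property. Let $\psi(z)=z/3$, or let $\psi(z)=z+t$ with $t$ triadic and $|t|\le2$. Then some good map equals $\psi$ on $B(0,2)$ and the identity off $B(0,R)$.
\end{lemma}

\begin{proof}
We may conjugate by a power of $3$. So it suffices to prove the statement with $2$ replaced by some small $r_0>0$.

Let $e_1=(1,-\eps)$ and $e_2=(\eps,1)$, and let $\Pi$ be the open square with vertices $\pm e_1\pm e_2$. The rotation
\[P=\frac1{1+\eps^2}\begin{pmatrix}1-\eps^2&-2\eps\\2\eps&1-\eps^2\end{pmatrix}\]
satisfies $Pe_1=(1,\eps)$ and $Pe_2=(-\eps,1)$. Hence on each side of $3^{-l}\Pi$ it agrees with a reflection in a coordinate axis followed by a triadic translation. Such a map is admissible.

If $r_1$ is small and $r_0$ is much smaller, there is a Lipschitz map $\varphi$, equal to $\psi$ on $B(0,r_1)$ and to the identity off $B(0,1/2)$, such that $\|D\varphi-\lambda I\|\le\eps/100$ for a function $\lambda$ with values in $[1/3,1]$. For a translation, use a cut-off function. For $z/3$, take $\varphi(z)=\lambda(|z|)z$ with $|r\lambda'(r)|\le\eps/100$.

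Choose $l$, and decrease $r_0$, so that $\Pi'=3^{-l}\overline\Pi$ satisfies $B(0,r_0)\subset\psi^{-1}(\Pi')\subset B(0,r_1)$ for all our $\psi$. The cell $(\Pi\setminus\psi^{-1}(\Pi'),P\circ\varphi,0)$ has type $(9,3)$, so it is standard. On its boundary the map is given by finitely many admissible maps. Hence its defect is bounded, by \eqref{bdry} and Lemma \ref{adm}.

Let $F_\psi$ be the map given by Proposition \ref{fill}, and let $F_{\rm id}$ be the one obtained for $\psi=\varphi={\rm id}$. Then $F_{\rm id}^{-1}\circ F_\psi$ is the identity off $\Pi$ and equals $\psi$ on $\psi^{-1}(\Pi')$. It changes $\mu$ by a bounded factor on each of the three regions, so it is good.
\end{proof}

\subsection{Uniform biLipschitz homogeneity}
We prove Theorem \ref{main}(1) for $Q>2$. By Lemma \ref{metric}, it suffices to send $0$ to an arbitrary point $q$ by a $K$-good map, with $K$ independent of $q$.

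Fix an integer $L$ with $(1-2/\theta)L\ge1+\log_3R$. Choose $n_0$ with $|q|\le3^{-n_0}$, and put
\[n_i=n_0+iL,\qquad m_i=\lfloor-M(q,n_i)/\theta\rfloor,\qquad l_i=L-(m_{i+1}-m_i).\]
Then $m_0=n_0+O(1)$ and $0\le l_i\le2L/\theta+1$. So the discs $B_i=B(0,3^{-m_i}R)$ satisfy $B_{i+1}\subset B(0,3^{-m_i})$. Choose $c_i\in3^{-n_i}\Z^2$ with $|c_i-q|\le3^{-n_i}$ and $c_0=0$. Put $t_i=3^{n_i}(c_{i+1}-c_i)$, which has level $L$ and norm at most $2$.

Composing maps from Lemma \ref{moves}, we get a good map $G_i$ that equals $3^{-l_i}z+t_i$ on $B(0,2)$ and the identity off $B(0,R)$. There are finitely many possible pairs $(l_i,t_i)$. So the $G_i$ can be taken from a finite set independent of $q$.

Let $F_0(z)=3^{m_0-n_0}z$. Let $F_{i+1}=F_i$ off $B_i$, and let
\[F_{i+1}(z)=c_i+3^{-n_i}G_i(3^{m_i}z)\qquad(z\in B_i).\]
By induction, $F_i(z)=c_i+3^{m_i-n_i}z$ on a neighbourhood of $\overline{B_i}$. So the $F_i$ are uniformly quasiconformal homeomorphisms. They converge to a quasiconformal map $F$ with $F(0)=q$.

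On $B_i\setminus B_{i+1}$ the map $F$ is a composition of three maps. They multiply $\mu$ by $\omega^{\theta m_i}$, by a factor $\approx1$, and by a factor $\approx\omega^{M(q,n_i)}$. The product is $\approx1$, by the choice of $m_i$. Off $B_0$ the factor is $\omega^{\theta(m_0-n_0)}\approx1$. Thus $F$ is $K$-good with $K$ independent of $q$. \qed

\subsection{Failure of the Poincar\'e inequality}
Since $\alpha_0(2\alpha_0+\alpha_1)=1$, there is an increasing function $\phi(x)$ whose increment on each triadic interval $I$ of level $n$ is $\alpha_0^n\ell(I)$. Regard $\phi$ as a function of $z=(x,y)$. If $|z-z'|\approx3^{-n}$, then
\[|\phi(z)-\phi(z')|\le C(\alpha_0/\alpha_1)^{N(y,n)}d(z,z').\]
So $\phi$ is Lipschitz on $X_Q$. Its pointwise Lipschitz constant, which is an upper gradient, vanishes wherever $y$ has infinitely many digits $1$. This is the case $\mu$-almost everywhere. But $\phi$ is constant on no ball. This proves Theorem \ref{main}(4) for $Q>2$.

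\section{The Ahlfors $2$-regular example}

Now let $Q=2$. We work on the torus $\mathbb T=\R^2/\Z^2$ and lift sets, functions and maps to $\R^2$.

\subsection{A countable family of maps}
Let $S=[-2,2]^2$, and let $L$ be an absolute constant, fixed below. Let $\mathcal T$ be the finite set of maps $\tau(z)=3^{-l}z+t$ with $2\le l\le2L$ and $t\in3^{-l}\Z^2\cap[-1,1]^2$. For $\tau,\tau'\in\mathcal T$, fix a biLipschitz homeomorphism $\varphi_{\tau,\tau'}$ of $\R^2$ that is the identity off $S$ and equals $\tau'\tau^{-1}$ on $\tau S$.

A \emph{code} is a sequence of maps $\sigma_0,\sigma_1,\dots$ such that $\sigma_0(z)=c+z/9$ with $c\in\frac19\Z^2$, and $\tau_i=\sigma_i^{-1}\sigma_{i+1}\in\mathcal T$. Two codes $(\sigma_i)$ and $(\sigma'_i)$ determine biLipschitz homeomorphisms $g_i$ of $\mathbb T$ as follows. The map $g_0$ is the translation $\sigma_0'\sigma_0^{-1}$. The map $g_{i+1}$ equals $g_i$ off $\sigma_iS$, and equals $\sigma_i'\varphi_{\tau_i,\tau_i'}\sigma_i^{-1}$ on $\sigma_iS$.

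These maps are uniformly quasiconformal. For each $i$, only finitely many maps $g_i$ occur as the codes vary.

\subsection{Existence of an almost invariant weight}
Choose $r_n$ with $1/r_n\in\mathbb N$, $r_1\le1/100$ and $r_{n+1}\le r_n^2$. Put $a_n=1/(10\sqrt n)$. Let $O_n$ be the union of the open discs of radius $a_nr_n$ centred on $r_n\Z^2$, and let
\[E_j=\mathbb T\setminus\bigcup_{n\ge j}O_n.\]
We take each $r_n$ so small that, for every $j<n$, the set $O_n$ covers at least the fraction $a_n^2$ of $\mathbb T\setminus(O_j\cup\dots\cup O_{n-1})$. Since $\sum a_n^2=\infty$, the compact sets $E_j$ have area zero.

We define continuous functions $u_j:\mathbb T\to[0,1]$ and radii $R_j$ by induction. Put $U_j=u_1+\dots+u_j$, with $U_0=0$ and $R_0=1$. Choose $R_j<R_{j-1}$ among the $r_n$, so small that $U_{j-1}$ oscillates by at most $1$ on discs of radius $10R_j$. Let $\mathcal F_j$ be the finite set of all maps $g_i^{\pm1}$ with $i\le\log_3(1/R_j)$. Take a continuous function $\chi:\mathbb T\to[0,1]$ equal to $1$ on $E_j$, and put
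\[u_j(z)=\max\bigl\{(1-2^{-j}l)\,\chi(f_1\circ\dots\circ f_l(z)):\ 0\le l\le2^j,\ f_1,\dots,f_l\in\mathcal F_j\bigr\}.\]
Then
\begin{equation}\label{inv}
u_j=1\text{ on }E_j,\qquad|u_j\circ g-u_j|\le2^{-j}\quad\text{for }g\in\mathcal F_j.
\end{equation}
Only finitely many biLipschitz maps occur in the definition of $u_j$, and $E_j$ is null. So we can choose $\chi$ such that the support of $u_j$ has area at most $e^{-3j}R_j^2$.

Put $U=\sum u_j$, which is finite almost everywhere. Let $d\mu=e^{2U}dz$ and $\lambda(z,r)=\mu(B(z,r))^{1/2}/r$. The part of $\mathbb T$ where $U\ne U_j$ has $\mu$-measure at most $\sum_{i>j}e^{2i}e^{-3i}R_i^2\le R_{j+1}^2$. Hence, with absolute constants,
\begin{equation}\label{lam}
\lambda(z',r)\approx e^{U_j(z)}\qquad\text{if }R_{j+1}\le r\le R_j\text{ and }|z-z'|\le R_j.
\end{equation}
By periodicity $\lambda\approx1$ for $r\ge1$. It follows that $\mu$ is doubling. Since $R_{j+1}\le R_j/100$, it also follows that
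\begin{equation}\label{slow}
c\le\lambda(z,r')/\lambda(z,r)\le C(r/r')^{1/4}\qquad(r'\le r).
\end{equation}

Let $d_n$ be the length metric with density $e^{U_n}$, and let $r=|z-z'|$. If $R_{j+1}\le r\le R_j$ and $n\ge j$, then $U_n\ge U_j(z)-2$ on $B(z,r)$. So $d_n(z,z')\ge c\,d_\mu(z,z')$ by \eqref{lam}. The same is clear for $r\ge1$.

For the reverse inequality, average over the two-segment paths from $z$ to $z'$ whose corner lies on the perpendicular bisector, within $r/2$ of the midpoint. With the Cauchy--Schwarz inequality and \eqref{slow}, this gives
\begin{align*}
d_n(z,z')&\le C\sum_{\zeta\in\{z,z'\}}\int_{B(\zeta,r)}\frac{e^{U(\xi)}}{|\xi-\zeta|}\,d\xi\\
&\le C\sum_{\zeta\in\{z,z'\}}\sum_{l\ge0}\mu(B(\zeta,2^{-l}r))^{1/2}\le C\,d_\mu(z,z').
\end{align*}
So Lemma \ref{metric} applies. It defines $X_2$ and gives Theorem \ref{main}(2).

Being quasisymmetric to $\R^2$, the space $X_2$ is linearly locally contractible. By a theorem of Semmes \cite{Se}, a complete, connected, orientable, linearly locally contractible, Ahlfors $n$-regular $n$-manifold satisfies a weak $(1,1)$-Poincar\'e inequality. This gives (4).

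\subsection{Uniform biLipschitz homogeneity}
Given a point $q$, choose integers $n_i$ with $n_0=2$ and $3^{-n_i}\lambda(q,3^{-n_i})\approx3^{-Li}$. By \eqref{slow}, we have $2\le n_{i+1}-n_i\le2L$ if $L$ is a large absolute constant. This fixes $L$. Let $c_i$ be a point of $3^{-n_i}\Z^2$ nearest to $q$. The maps $\sigma_i(z)=c_i+3^{-n_i}z$ form a code.

Do the same for a second point $q'$. The maps $g_i$ of the two codes converge to a map $g$ with $g(q)=q'$, which is quasiconformal with an absolute constant. We check that its lift is uniformly good.

On $\sigma_iS\setminus\sigma_{i+1}S$ we have $g=g_{i+1}$. Put $r=3^{-n_i}$ and $r'=3^{-n_i'}$, and choose $j$ with $R_{j+1}<\max(r,r')\le R_j$. Since $r\lambda(q,r)\approx r'\lambda(q',r')$, inequality \eqref{slow} gives
\[\min(r,r')\ge c\max(r,r')^{4/3}\ge cR_{j+2}.\]
So $\lambda(q,r)\approx e^{U_j(q)}$ and $\lambda(q',r')\approx e^{U_j(q')}$. Also $i+1\le\log_3(1/R_{j+1})$, so $g_{i+1}\in\mathcal F_l$ for all $l>j$. By \eqref{inv}, for almost every $z$ in this annulus,
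\[U(g(z))-U(z)=U_j(g(z))-U_j(z)+O(1)=U_j(q')-U_j(q)+O(1).\]
Thus $g$ multiplies $\mu$ there by a factor $\approx(r'\lambda(q',r'))^2/(r\lambda(q,r))^2\approx1$. Off $\sigma_0S$ we have $g=g_0$, which lies in every $\mathcal F_l$, so the factor is again $\approx1$. This proves Theorem \ref{main}(1).

\subsection{Non-existence of biLipschitz discs}
By invariance of domain, part (3) of Theorem \ref{main} follows from the next proposition. Its proof adapts the argument of \cite{Bi}, which rests on the convergence of $\sum a_n^3$.

\begin{proposition}
There is no biLipschitz embedding $G$ of a Euclidean disc $V$ into $X_2$.
\end{proposition}

\begin{proof}
Suppose that $G$ exists. Constants may now depend on $G$. Since the $R_j$, $j\ge1$, form a subsequence of the $r_n$, estimate \eqref{lam} gives
\begin{equation}\label{sim}
d(z',z'')\approx\lambda(z,r_n)|z'-z''|\quad\text{for }z',z''\in B(z,r_{n-1}),\ |z'-z''|\ge r_{n+2}.
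\end{equation}

For $n\ge n_1$, with $n_1$ large, we construct segments $I_n\subset V$ and points $z_n\in G(I_n)$ with $|I_n|\approx\lambda_nr_n$, where $\lambda_n=\lambda(z_n,r_n)$. Start with any such segment at the centre of $V$. Let $s_n$ be the Euclidean distance between the images of the ends of $I_n$, divided by $|I_n|$. Then $s_n\approx1/\lambda_n$.

Given $I_n$, put $\rho=\lambda_nr_{n+1}$ and $a=a_{n+1}$. Consider the discs of $O_{n+1}$ near $G(I_n)$, with their radii doubled. By \eqref{sim}, their preimages lie in discs of radius $Ca\rho$ with $c\rho$-separated centres. Call the latter discs obstacles. There are $O(|I_n|/\rho)$ obstacles within distance $O(\rho)$ of $I_n$. By averaging, some line parallel to $I_n$ at distance at most $\rho$ meets only $O(a|I_n|/\rho)$ of them.

At each obstacle that it meets, replace a segment of the line of length $c\rho/2$, centred at the point nearest to the obstacle's centre, by the other two sides of an isosceles triangle of height $C'a\rho$. For $C'$ large and $a$ small, these detours are $c\rho/4$-separated and avoid all obstacles. Each adds length $O(a^2\rho)$.

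We obtain a polygonal path that avoids the obstacles, stays within $O(\rho)$ of $I_n$, and has its ends within $O(\rho)$ of those of $I_n$. Its length is at most $(1+Ca^3)|I_n|+C\rho$, and we can take it to consist of segments of length $\approx\rho$. By \eqref{sim} and the triangle inequality, one of these segments, which we call $I_{n+1}$, satisfies
\[s_{n+1}\ge(1-Ca_{n+1}^3-Cr_{n+1}/r_n)\,s_n.\]
Since $\lambda_{n+1}\approx\lambda_n$, we have $|I_{n+1}|\approx\lambda_{n+1}r_{n+1}$, with constants that do not depend on those for $I_n$. For large $n_1$ all segments stay near the centre of $V$, by \eqref{slow}. This completes the construction.

The errors are summable, so $\inf s_n>0$ and the $\lambda_n$ are bounded. On the other hand, the $z_n$ converge to a point $z$ that is within $Cr_{n+1}$ of $G(I_n)$ for every $n$. For $n>n_1$ the set $G(I_n)$ avoids the doubled discs of $O_n$, so $z\notin O_n$. Thus $z\in E_j$ for all $j>n_1$, and $U_j(z)\to\infty$ by \eqref{inv}. By \eqref{lam}, $\lambda_n\approx\lambda(z,r_n)\to\infty$. This is a contradiction.
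\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} V. N. Berestovski\u\i, \emph{Homogeneous manifolds with an intrinsic metric I, II}, Siberian Math. J. 29 (1988) and 30 (1989).

\bibitem{Bi} C. J. Bishop, \emph{An $A_1$ weight not comparable with any quasiconformal Jacobian}, Contemp. Math. 432 (2007), 7--18.

\bibitem{DKN} B. Deroin, V. Kleptsyn and A. Navas, \emph{Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire}, Acta Math. 199 (2007), 199--262.

\bibitem{EL} S. Eriksson-Bique and E. Le Donne, \emph{Non-smooth sub-Riemannian manifolds with non-integer dimension and a Poincar\'e inequality}, arXiv:2610.17863.

\bibitem{Fr} D. M. Freeman, \emph{Transitive bi-Lipschitz group actions and bi-Lipschitz parameterizations}, arXiv:1203.4535.

\bibitem{GQR} Q. Gu, H. Qiu and H.-J. Ruan, \emph{Metrics on the Sierpinski carpet by weight functions}, arXiv:1806.02947.

\bibitem{He} J. Heinonen, \emph{Lectures on analysis on metric spaces}, Springer, 2001.

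\bibitem{Ka} J.-P. Kahane, \emph{Trois notes sur les ensembles parfaits lin\'eaires}, Enseign. Math. 15 (1969), 185--192.

\bibitem{La} T. J. Laakso, \emph{Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$}, Bull. London Math. Soc. 34 (2002), 667--676.

\bibitem{LD} E. Le Donne, \emph{Doubling property for biLipschitz homogeneous geodesic surfaces}, J. Geom. Anal. 21 (2011), 783--806; arXiv:0811.0125.

\bibitem{LD2} E. Le Donne, \emph{Geodesic manifolds with a transitive subset of smooth biLipschitz maps}, Groups Geom. Dyn. 5 (2011), 567--602.

\bibitem{Mi} G. J. Minty, \emph{Monotone (nonlinear) operators in Hilbert space}, Duke Math. J. 29 (1962), 341--346.

\bibitem{MS} S. M\"uller and V. \v Sver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003), 715--742.

\bibitem{Se} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996), 155--295.

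\end{thebibliography}

\end{document}
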